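\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mr}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On period doubling universality for area-preserving maps without
reversibility, and its crossover under weak dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Period doubling universality for area-preserving maps is explained by the
renormalization theory of Eckmann, Koch and Wittwer. That theory, and the work
on invariant Cantor sets built upon it, assumes that the maps are reversible and
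preserve area exactly. It does not say what happens if either assumption fails.

In this paper we construct an area-preserving fixed point of period doubling
renormalization and show that it is hyperbolic in the space of all analytic twist
maps. There are exactly two unstable eigenvalues, a universal number $\delta>2$
and the number $2$, which belongs to the Jacobian. It follows that universality
holds on an open set of families of area-preserving maps, with no symmetry
assumed. It also follows that for a constant Jacobian $b$ close to $1$ the
period doubling parameters obey a universal scaling law in $b^{2^n}$, as predicted
by Zisook. The estimates are explicit and can be checked by hand.
\end{abstract}

\section{Introduction}

Feigenbaum \cite{F} and Coullet and Tresser \cite{CT} discovered that period
doubling parameters of unimodal families accumulate at a universal rate, and traced
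this to a hyperbolic fixed point of renormalization. Collet, Eckmann and Koch
\cite{CEK1} proved that this fixed point stays hyperbolic among strongly
dissipative maps in higher dimensions. The geometry of such maps was later
described by de Carvalho, Lyubich and Martens \cite{CLM}.

Area-preserving families have their own constants: the parameters accumulate with
ratio $8.721\ldots$, and the two directions of the plane scale by about $-0.249$
and $0.061$ \cite{H,CEK2,M}. Eckmann, Koch and Wittwer \cite{EKW} gave a
computer-assisted proof that renormalization has a hyperbolic fixed point among
\emph{reversible} area-preserving maps. Gaidashev and Koch \cite{GK} and Gaidashev
\cite{G} worked towards an analytic proof, and Gaidashev and Johnson \cite{GJ}
sharpened the spectral estimates. The invariant Cantor sets in this universality
class are rigid, by Gaidashev, Johnson and Martens \cite{GJM}. Str\"angberg
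\cite{S} showed that they lie on Lipschitz curves but on no smooth curve. All of
these results concern reversible maps.

Area-preserving maps need not be reversible \cite{RC}, and a small perturbation
need not preserve area. The reversible theory therefore leaves open whether the
conservative constants are seen in any open set of area-preserving families, and how
they give way to the dissipative ones. Numerical work suggests that reversibility is
irrelevant \cite{M}. Zisook \cite{Z} predicted that dissipation adds a single
unstable eigenvalue, equal to $2$, so that the $n$-th bifurcation feels the
Jacobian $b$ only through $b^{2^n}$. Quispel \cite{Q} computed the resulting
crossover in an approximate renormalization scheme. As far as we know, neither
statement has been proved.

In the present paper we prove both. We write maps as three-term recurrences and
renormalize by eliminating every second point, with the origin at the fixed point.
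This is Helleman's scheme \cite{H} without its truncation. On an explicit complex
domain we show that renormalization is a crossed mapping in the sense of Hubbard
and Oberste-Vorth \cite{HO}, so that hyperbolicity follows from the Schwarz lemma.
The dissipative directions are then handled by an exact linear equation for the
logarithm of the Jacobian.

Three things are not proved here. First, our fixed point is reversible and its
scaling factor lies in an interval containing $-0.249$. We expect it to be the one
found in \cite{EKW}, but we have not checked that their enclosure lies in our domain,
and we use none of their results. Second, our estimates give only $\delta>2$ for the
number whose observed value is $8.721\ldots$. Third, we do not follow the
unstable manifold all the way to the Feigenbaum fixed point. That would be a natural
route to the period doubling case of the conjecture, recorded in \cite{Y}, that the
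curve of infinitely renormalizable H\'enon maps extends over all Jacobians in
$[0,1)$.

\subsection{Structure of the paper}

Section 2 defines the renormalization operator, recalls the general facts we need,
and ends with the main results. Section 3 constructs the fixed point and proves
hyperbolicity among all area-preserving maps. Section 4 treats perturbations that do
not preserve area. Section 5 derives universality and the crossover law.

\section{Renormalization of twist maps}

Let $(x,y)\mapsto(X,Y)$ be a twist map, so that $y$ and $Y$ are functions of
the pair $(x,X)$. We call such a pair a \emph{bond}. The first coordinates of three
consecutive points of an orbit satisfy the \emph{recurrence}
\[
 E(x_-,x,x_+):=y(x,x_+)-Y(x_-,x)=0 .
\]
In bond coordinates the map is $F_E\colon(x_-,x)\mapsto(x,x_+)$. We are free to
multiply $E$ by a constant and to change $x$ affinely. Write
$\partial_-,\partial_0,\partial_+$ for the partial derivatives of $E$. Then
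\[
 \partial_+E=K^+(x,x_+),\qquad \partial_-E=K^-(x_-,x),
\]
and $K^-/K^+$ is the Jacobian of the original map. The H\'enon map
$H_{a,b}(x,y)=(a-x^2-y,\,bx)$ has the recurrence $x^2-a+x_++bx_-=0$.

We use the convex domains
\begin{align*}
 \Omega&=\{(x,X)\in\C^2:\ |x+X+0.48|<0.65,\ |x-X|<2.75\},\\
 \cT&=\{(x_-,x,x_+):\ (x_-,x)\in\Omega,\ (x,x_+)\in\Omega\}.
\end{align*}
Let $\cX$ be the affine Banach space of holomorphic functions $E$ on $\cT$ with
bounded derivatives up to order three, such that
\[
 \partial_-\partial_+E=0,\qquad E(0)=0,\qquad K^+(0)=1,\qquad \partial_0^2E(0)=2 .
\]
The origin is a fixed point of $F_E$. Its multipliers are the roots of
$\mu^2+T\mu+K^-(0)$, where $T=\partial_0E(0)$. Let $\cA\subset\cX$ be the subspace
of area-preserving recurrences, those with $K^-=K^+=:K$. If $E$ is symmetric under
$x_-\leftrightarrow x_+$, then $(x,X)\mapsto(X,x)$ conjugates $F_E$ to its inverse.
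This is the reversible case, and we do not assume it.

Suppose that $p,v$ is an orbit of period two, that is $E(p,v,p)=E(v,p,v)=0$. Let
$z(\xi,\eta)$ solve $E(\xi,z,\eta)=0$ with $z(p,p)=v$. The second iterate has the
recurrence
\[
 \tilde E(x_-,x,x_+)=E\big(z(x_-,x),\,x,\,z(x,x_+)\big).
\]

\begin{definition}
Put $\gamma=\frac12\partial_0^2\tilde E(p,p,p)$ and
$s=-\gamma^{-1}\partial_+\tilde E(p,p,p)$. The \emph{renormalization} of $E$ is
\[
 RE(x_-,x,x_+)=(\gamma s^2)^{-1}\,\tilde E(p-sx_-,\ p-sx,\ p-sx_+).
\]
\end{definition}

The orbit $p,v$ will be specified in Lemma~\ref{lem:orbit}, and continued
analytically from there. A hat denotes a quantity belonging to $RE$. For
$(x,X)\in\Omega$ put $\xi=p-sx$, $\eta=p-sX$ and $z=z(\xi,\eta)$. Superscripts $L$
and $R$ denote evaluation at the bonds $(\xi,z)$ and $(z,\eta)$, and
$d=\partial_0E(\xi,z,\eta)$. Implicit differentiation gives
\begin{equation}\label{eq:K}
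 \hat K^\pm(x,X)=\frac{(K^\pm)^L\,(K^\pm)^R}{\gamma\,s\,d}.
\end{equation}
In particular $R$ preserves $\cA$, and it replaces a constant Jacobian $b$ by $b^2$.

We need the stable manifold theorem and the inclination lemma for a hyperbolic fixed
point in a Banach space, see \cite{R}. We also need the following form of the
Schwarz lemma.

\begin{lemma}[Earle and Hamilton \cite{EH}]\label{lem:EH}
Let $f\colon U\to V$ be a holomorphic map between bounded domains in Banach spaces,
with $f(U)$ at positive distance from the complement of $V$. Then $f$ contracts the
Kobayashi metric by a uniform factor $\theta<1$. If $U=V$, then $f$ has a unique
fixed point.
\end{lemma}

In \cite{EH} the Carath\'eodory metric is used. The proof is the same for both
metrics: for a fixed small $\epsilon>0$ and every $u\in U$, the map
$f+\epsilon(f-f(u))$ still takes values in $V$. The Kobayashi metric of a product is
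the maximum of the metrics of the factors.

We can now state the main results. Families are always real analytic.

\begin{theorem}\label{thm:hyp}
The operator $R$ has a real, reversible fixed point $E_*\in\cA$, with
$0.235<s<0.264$. It is analytic near $E_*$ in $\cX$, and its derivative at $E_*$ is
compact. The spectrum of this derivative outside the open unit disc consists of two
simple eigenvalues, $\delta>2$ and $2$. For the restriction of $R$ to $\cA$ it
consists of $\delta$ alone.
\end{theorem}

A one-parameter family of area-preserving maps is called \emph{transversal} at
$a_\infty$ if, after finitely many renormalizations, it crosses the stable manifold
of $E_*$ in $\cA$ transversally at that parameter.

\begin{theorem}\label{thm:univ}
Every family $F_a$ of area-preserving maps that is holomorphic and sufficiently
close to $H_{a,1}$ on $\{|x|,|y|<25,\ |a-4.136|<0.1\}$ is transversal at some
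$a_\infty$. No reversibility is required.

For every transversal family the renormalizations of $F_{a_\infty}$ converge
exponentially to $E_*$. For all large $n$ there is a period doubling parameter
$a_n$, at which the trace of an orbit of period $2^n$ passes through $-2$ with
nonzero speed, and $\delta^n(a_\infty-a_n)$ has a finite nonzero limit.
\end{theorem}

\begin{theorem}\label{thm:cross}
There are $\beta_0>0$ and a nonvanishing real analytic function $\Phi$ on
$[-\beta_0,\beta_0]$, with $\Phi(0)=1$, with the following property. Let $F_{a,b}$
be a family with constant Jacobian $b$ such that $F_{a,1}$ is transversal, for
instance the H\'enon family. For large $n$ the period doubling parameters $a_n$ and
$a_{n+1}$ continue analytically to all $b$ with $|2^n\log b|\le\beta_0$. Uniformly in
this range,
\[
 a_{n+1}(b)-a_n(b)=A\,\delta^{-n}\big(\Phi(2^n\log b)+o(1)\big)
 \qquad(n\to\infty).
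\]
Only the constant $A\neq0$ depends on the family.
\end{theorem}

Thus the ratio $(a_n-a_{n-1})/(a_{n+1}-a_n)$ is asymptotic to the universal function
$\delta\,\Phi(\beta/2)/\Phi(\beta)$ of $\beta=\log b^{2^n}$.

\section{Hyperbolicity among area-preserving maps}

In this section $E\in\cA$. We write $E=Tx+\sigma$ and regard $T$ as the unstable and
$\sigma$ as the stable coordinate. The idea is to prescribe $\sigma$ and the new
coordinate $\hat T$, and to show that the old $T$ and the new $\hat\sigma$ lie well
inside their domains. All quantities are complex.

We write $a\pm r$ for a number within distance $r$ of $a$, and $a\mr r$ for a number
$ae^\zeta$ with $|\zeta|\le r$. The numerical bounds below follow from the triangle
inequality and the rules
\begin{gather*}
 (a\pm r)(a'\pm r')=aa'\pm\big((|a|+r)(|a'|+r')-|aa'|\big),\qquad
 \frac{a\pm r}{a'\pm r'}=\frac a{a'}\pm\frac{r+|a/a'|r'}{|a'|-r'},\\
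 a\mr r=a\pm|a|(e^r-1),\qquad 1\pm r=1\mr{-\log(1-r)} .
\end{gather*}
All radii are rounded upwards.

Subscripts on functions of a bond denote partial derivatives. Put
\[
 \varphi=\log K,\quad c=\partial_0^2E,\quad c'=\partial_0^3E,\quad
 k=\tfrac12(\varphi_1+\varphi_2)(0),\quad k'=\tfrac12(\varphi_1-\varphi_2)(0).
\]
None of these depends on $T$.

\begin{definition}
Let $D=\{T:|T-2.543|<0.13\}$. Let $\cU$ be the bounded open set of those $\sigma$ for
which $K=e^\varphi$ on $\Omega$ and
\begin{gather*}
 |k+0.027|<0.007,\qquad |k'|<0.003,\qquad \sup_{\cT}|c'-0.004|<0.015,\\
 \sup_\Omega|\varphi_{12}-0.002|<0.002,\qquad
 \sup_\Omega|\varphi_{ii}-\varphi_{12}|<0.0014\quad(i=1,2).
\end{gather*}
\end{definition}

Write $N=x+X$. For $\sigma\in\cU$, integration along the ray from the origin gives
\begin{equation}\label{eq:taylor}
\begin{aligned}
 \varphi_1&=k+k'+0.002N\pm(0.002|N|+0.0014|x|),\\
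 \varphi_2&=k-k'+0.002N\pm(0.002|N|+0.0014|X|),\\
 \varphi_1-\varphi_2&=2k'\pm0.0014(|x|+|X|),\\
 \varphi&=kN+k'(x-X)+0.001N^2\pm\big(0.001|N|^2+0.0007(|x|^2+|X|^2)\big).
\end{aligned}
\end{equation}

We begin with the orbit of period two. Put
\begin{gather*}
 n=p+v,\quad h=v-p,\quad d_v=\partial_0E(p,v,p),\quad d_p=\partial_0E(v,p,v),\\
 K(p,v)=We^{\Delta},\quad K(v,p)=We^{-\Delta},\quad S=K(p,v)+K(v,p).
\end{gather*}
For an orbit of period two, the definition of $R$ gives
\begin{equation}\label{eq:That}
 s=\frac{W^2}{\gamma d_v},\qquad d_vd_p=S^2-(2+\hat T)W^2 .
\end{equation}

\begin{lemma}\label{lem:orbit}
Let $\sigma\in\cU$, and let either \emph{(A)} $\hat T\in D$ or \emph{(B)}
$|\hat T-2|<0.001$. There are $T,p,v$, holomorphic in $(\hat T,\sigma)$, such that
$p,v$ is an orbit of period two of $Tx+\sigma$ satisfying \eqref{eq:That}, and
\begin{equation}\label{eq:nh}
 n=-0.51\pm0.11,\qquad h=2.06\pm0.19 .
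\end{equation}
In case \emph{(A)}, $T=2.543\pm0.064$ and $d_v=4.1314\,W\mr{0.0153}$. In case
\emph{(B)}, $T=2.482\pm0.046$.
\end{lemma}

\begin{proof}
Let $(n,h)$ range over the polydisc \eqref{eq:nh}. Then $p=-1.285\pm0.15$,
$v=0.775\pm0.15$, $|p|^2+|v|^2\le2.724$ and $|p|+|v|\le2.334$. The triangle with
vertices $0$, $(p,v)$ and $(v,p)$ lies in $\Omega$, and on it $N=-0.25\pm0.37$. Since
$K_{ij}=K(\varphi_{ij}+\varphi_i\varphi_j)$, on this triangle \eqref{eq:taylor} gives
\begin{gather*}
 \varphi_i=-0.0275\pm0.014,\qquad |\varphi_1-\varphi_2|\le0.0093,\qquad
 K=1\pm0.031,\\
 K_{12}=0.0028\pm0.0032,\qquad |K_{ii}-K_{12}|\le0.0019 .
\end{gather*}
On the side joining $(p,v)$ to $(v,p)$ it gives
\begin{equation}\label{eq:side}
 \varphi_1=k+k'-0.001\pm0.0035,\qquad \varphi_2=k-k'-0.001\pm0.0035 .
\end{equation}
We have $\partial_+c=K_{11}$ and $\partial_-c=K_{22}$. Integrating from the origin
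and using \eqref{eq:taylor} once more, we obtain
\begin{equation}\label{eq:Wc}
\begin{gathered}
 W=1.014\mr{0.01},\qquad |\Delta|\le0.0091,\\
 c(p,v,p)=1.996\pm0.0301,\qquad c(v,p,v)=1.999\pm0.033 .
\end{gathered}
\end{equation}
On the segment $I$ from $(p,v,p)$ to $(v,p,v)$ we have $c=1.998\pm0.034$.

Now define error terms by
\begin{align}
 E(p,v,p)-E(v,p,v)&=h\big(T-2+(1-k)n\big)+R_1-R_2,\label{eq:e0}\\
 E(v,p,v)-E(p,v,p)&=h\big(S-\tfrac12(d_v+d_p)+\epsilon_1\big),\label{eq:e1}\\
 d_v-d_p&=h(2+\epsilon_2),\label{eq:e2}\\
 2E(p,v,p)&=v(d_v+T)+p(2+S)+\epsilon_3,\label{eq:e3}\\
 2E(v,p,v)&=p(d_p+T)+v(2+S)+\epsilon_4,\label{eq:e4}
\end{align}
where $R_1$ and $R_2$ are the remainders of the second order Taylor expansion of $E$
at $(p,v,p)$ and $(v,p,v)$. These terms are holomorphic in $(n,h,\sigma)$ and do not
depend on $T$.

Equation \eqref{eq:e1} is the trapezoid rule on $I$. Hence $|\epsilon_1|$ is at most
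$|h|^2/12$ times the supremum of the modulus of
\[
 (\partial_--\partial_0+\partial_+)^3E=-c'+(3K_{11}-3K_{12}+K_{22})(x,x_+)
 +(K_{11}-3K_{12}+3K_{22})(x_-,x).
\]
This modulus is at most $0.0016+0.015+2\cdot0.0032+8\cdot0.0019=0.0382$. The number
$2+\epsilon_2$ is the mean of $c-K_1(x,x_+)-K_2(x_-,x)$ over $I$. Equation
\eqref{eq:e3} is the trapezoid rule on the ray to $(p,v,p)$. So $|\epsilon_3|$ and
$|R_1|$ are at most one sixth of the supremum of the third derivative along this ray,
which is bounded by
\[
 0.012\,|p|\,(3|vn|+|p|^2)+0.0038\,|p|\,(3|v|^2+|p|^2)+0.019\,|v|^3 .
\]
The same holds for $\epsilon_4$ and $R_2$, with $p$ and $v$ exchanged. Altogether
\begin{gather*}
 |\epsilon_1|\le0.0162,\qquad \epsilon_2=0.054\pm0.064,\qquad
 |\epsilon_3/p|\le0.013,\qquad |\epsilon_4/v|\le0.027,\\
 |R_1|\le0.018,\qquad |R_2|\le0.021 .
\end{gather*}

Let $\rho=W\big(2+\hat T+(2S\epsilon_1+\epsilon_1^2)/W^2\big)^{1/2}$, with the
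principal root. Consider the map $(T,n,h)\mapsto(T',n',h')$ given by
\begin{gather*}
 T'=2+\frac{(2+\hat T)W^2-2\epsilon_1T+(2+S)(\epsilon_3/p+\epsilon_4/v)
 +\epsilon_3\epsilon_4/(pv)}{T+2+2S},\\
 n'=\frac{2-T'-(R_1-R_2)/h}{1-k},\qquad h'=\frac{2\rho}{2+\epsilon_2},
\end{gather*}
where $T$ ranges over the disc in the statement. Using $W^2=1.0282\pm0.0208$ and
$S=2.028\pm0.0205$ we find the following bounds.
\[
\begin{array}{l|ll}
 &\text{(A)}&\text{(B)}\\ \hline
 \text{numerator in }T'&4.6711\pm0.478&4.1128\pm0.329\\
 \text{denominator in }T'&8.599\pm0.105&8.538\pm0.087\\
 \rho/W&2.13143\pm0.0463&2\pm0.0166\\
 T'&2.543\pm0.0635&2.482\pm0.0445\\
 n'&-0.529\pm0.087&-0.469\pm0.068\\
 h'&2.105\pm0.138&1.975\pm0.102
\end{array}
\]
In both cases the polydisc is mapped strictly into itself. There is thus a unique
fixed point, and it is holomorphic in $(\hat T,\sigma)$.

At the fixed point, \eqref{eq:e0} shows that $E(p,v,p)$ and $E(v,p,v)$ have a common
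value $O$. By \eqref{eq:e1} and \eqref{eq:e2},
\[
 d_v=S+\epsilon_1+\rho,\qquad d_p=S+\epsilon_1-\rho .
\]
This gives the second equation in \eqref{eq:That} and the bound on $d_v$. Put
$u_3=2+S+\epsilon_3/p$ and $u_4=2+S+\epsilon_4/v$. The equation $T'=T$ now reads
$(d_v+T)(d_p+T)=u_3u_4$. On the other hand, \eqref{eq:e3} and \eqref{eq:e4} give
\[
 p\big((d_v+T)(d_p+T)-u_3u_4\big)=2O\,(d_v+T-u_4).
\]
The last factor equals $T-2+\rho+\epsilon_1-\epsilon_4/v$, which is not zero. Hence
$O=0$.
\end{proof}

We write $T=\tau(\hat T,\sigma)$ for this solution. The orbit $p,v$ has trace
$-\hat T\ne2$, so it depends analytically on $E$. Thus $\hat T$ is locally a
holomorphic function of $(T,\sigma)$.

Next we compute the derivatives of $RE$. With $c$ and $c'$ evaluated at
$(\xi,z,\eta)$, put
\begin{gather*}
 g=c/d,\qquad m_1=K^L/d,\qquad m_2=K^R/d,\qquad \kappa_i=sm_i,\qquad
 y_i=\kappa_ig,\\
 l=\varphi_2^L,\qquad r=\varphi_1^R,\qquad \tilde l=l/g,\qquad \tilde r=r/g .
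\end{gather*}
These are functions of $(x,X)$, and $\partial_iz=\kappa_i$. The \emph{mirror image} of
a formula is obtained by exchanging $L\leftrightarrow R$, $1\leftrightarrow2$ and
$l\leftrightarrow r$.

\begin{lemma}\label{lem:formulas}
The following identities and their mirror images hold:
\begin{align}
 \hat\varphi_2&=-s\varphi_2^R+\kappa_2(l+2r)-y_2,\label{eq:f1}\\
 \hat\varphi_{12}&=y_1y_2B-s\kappa_2\varphi_{12}^L-s\kappa_1\varphi_{12}^R,
 \label{eq:f2}\\
 \hat\varphi_{22}-\hat\varphi_{12}&=y_2(y_2-y_1)B+y_2^2B'+s^2\varphi_{22}^R
 +s\big(\kappa_2\varphi_{12}^L-(3\kappa_2-\kappa_1)\varphi_{12}^R\big)\notag\\
 &\qquad+sy_2\varphi_2^R(1-\tilde l-2\tilde r),\label{eq:f3}
\end{align}
where
\begin{align*}
 B&=2-3(\tilde l+\tilde r)+2\tilde l^2+3\tilde l\tilde r+2\tilde r^2
 +(2\varphi_{22}^L+2\varphi_{11}^R-c'/d)/g^2,\\
 B'&=(\tilde l-\tilde r)(2-2\tilde l-3\tilde r)
 +(\varphi_{11}^R-\varphi_{22}^L)/g^2 .
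\end{align*}
Moreover, put
\begin{align*}
 P_2&=3\varphi_2^R+m_2(g-3r),\\
 Q_2&=4\varphi_{22}^R-2(\varphi_2^R)^2-6m_2\varphi_{12}^R+4m_2^2\varphi_{11}^R
 +P_2^2+m_2^2(7r^2-6rg+2g^2-c'/d),
\end{align*}
and let $P_1,Q_1$ be their mirror images. Then
\begin{align}
 2\gamma&=c(v,p,v)-(dm_1^2P_1)(0,0)-(dm_2^2P_2)(0,0),\label{eq:f4}\\
 \hat c'(x_-,x,x_+)&=-\frac s\gamma\Big(c'_0-(dm_1^2Q_1)(x,x_+)
 -(dm_2^2Q_2)(x_-,x)\Big),\label{eq:f5}
\end{align}
where $c'_0$ is the value of $c'$ at the triple that enters the definition of
$RE(x_-,x,x_+)$.
\end{lemma}

\begin{proof}
Implicit differentiation of $E(\xi,z,\eta)=0$ gives
\begin{gather*}
 \partial_\eta z=-m_2,\qquad \partial_\eta\log d=-m_2(g-r),\qquad
 \partial_\eta g=-m_2\big(c'/d-\varphi_{11}^R-r^2-g^2+gr\big),\\
 \partial_\eta\log m_1=-m_2(l+r-g),\qquad
 \partial_\eta\log m_2=\varphi_2^R-m_2(2r-g),
\end{gather*}
together with the mirror images for $\partial_\xi$. By \eqref{eq:K},
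$\hat\varphi=\varphi^L+\varphi^R-\log d+\mathrm{const}$. Differentiating once and
twice, with $\partial_X=-s\partial_\eta$, gives \eqref{eq:f1}--\eqref{eq:f3}. Next,
$\partial_0\tilde E$ equals $\partial_0E$, minus $dm_1^2$ on the right bond, minus
$dm_2^2$ on the left bond. Differentiating this once and twice in the middle variable
gives \eqref{eq:f4} and \eqref{eq:f5}.
\end{proof}

We are now ready for the main estimate.

\begin{lemma}\label{lem:stable}
In case \emph{(A)} of Lemma~\ref{lem:orbit}, the renormalization is defined on a
neighbourhood of the closure of $\cT$ and satisfies
\begin{equation}\label{eq:better}
\begin{gathered}
 \hat k=-0.0268\pm0.0063,\qquad|\hat k'|\le0.0026,\qquad \hat c'=0.004\pm0.014,\\
 \hat\varphi_{12}=0.00203\pm0.00166,\qquad
 |\hat\varphi_{ii}-\hat\varphi_{12}|\le0.00131 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Estimates at the origin.} At $(x,X)=(0,0)$ we have $d=d_v$. By
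Lemma~\ref{lem:orbit} and \eqref{eq:Wc},
\[
 m_i=0.24205\mr{0.0244},\qquad dm_i^2=0.24544\mr{0.0435},\qquad
 g=0.47646\mr{0.0405}.
\]
By \eqref{eq:side},
\[
 P_i=m_ig+3(1-m_i)(k-0.001)\pm3(1+|m_i|)\cdot0.0065=0.0517\pm0.049 .
\]
Hence \eqref{eq:f4} gives $\gamma=0.987\mr{0.031}$. By \eqref{eq:That},
$s=W/(\gamma\,d_v/W)$ and $y_{1,2}=ye^{\pm\Delta}$ with
$y=c(p,v,p)/(\gamma(d_v/W)^3)$. Therefore
\[
 s=0.2487\mr{0.0565},\qquad \kappa_i=0.0602\mr{0.081},\qquad y=0.02868\mr{0.0923}.
\]
We take half the sum of \eqref{eq:f1} and its mirror image, and insert
\eqref{eq:side}. This gives
\begin{align*}
 \hat k&=\big(\tfrac32(\kappa_1+\kappa_2)-s\big)(k-0.001)
 +\tfrac12(\kappa_2-\kappa_1)k'-\tfrac12(y_1+y_2)\pm0.00161\\
 &=(-0.0681\pm0.03)(-0.028\pm0.007)-(0.02868\pm0.00306)\pm0.00162,
\end{align*}
which is the bound on $\hat k$. Half the difference is
\[
 \hat k'=-\tfrac s2(\varphi_1^L-\varphi_2^R)+\tfrac14(\kappa_1+\kappa_2)(l-r)
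 +\tfrac12(\kappa_1-\kappa_2)\big(\tfrac32(l+r)-g\big).
\]
So $|\hat k'|\le(0.2632+0.0653)\cdot0.0065+0.0006\cdot0.621<0.0026$.

\emph{Continuation of $z$.} On $\Omega$ we have $N=-0.48\pm0.65$,
$x,X=-0.24\pm1.7$ and $|x|+|X|\le2.974$. Hence, by \eqref{eq:taylor},
\[
 \varphi_i=-0.028\pm0.0164,\qquad |K_{ii}|\le0.0078 .
\]
Also $\xi-p$ and $\eta-p$ are $0.06\pm0.452$. We continue $z$ along the rays from the
origin for as long as
\begin{equation}\label{eq:boot}
 z-v=-0.03\pm0.07,\qquad d^2/d_v^2=0.971\mr{0.068}.
\end{equation}
Both conditions hold strictly at the origin. While they hold,
\begin{equation}\label{eq:inside}
 \xi+z=-0.48\pm0.632,\qquad z-\xi=1.97\pm0.712,
\end{equation}
and likewise for $\eta$. So the bonds $(\xi,z)$ and $(z,\eta)$ stay in a compact
subset of $\Omega$. Compared with their values at the origin, $K^L$ and $K^R$ change
by a factor $1\mr{0.0255}$, and $c$ changes by a factor $1\mr{0.0051}$. It follows
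that
\begin{equation}\label{eq:global}
\begin{aligned}
 &d=4.128\mr{0.06},&&g=0.4835\mr{0.08},&&\tilde l,\tilde r=-0.058\pm0.042,\\
 &m_i=0.2456\mr{0.085},&&dm_i^2=0.2491\mr{0.129},&&\kappa_i=0.0611\mr{0.141},\\
 &y_i=0.02954\mr{0.201}.
\end{aligned}
\end{equation}
Integrating $\partial_iz=\kappa_i$ gives $z-v=0.0611N\pm0.0276=-0.03\pm0.068$. Next,
\[
 \partial_1(d^2)=2scK^L(1-\tilde l),\qquad \partial_2(d^2)=2scK^R(1-\tilde r).
\]
After division by $d_v^2$, these two expressions share the factor
$2y\,c/c(p,v,p)$. Each of the remaining factors is $1.058(1\pm0.077)$. Therefore
\[
 d^2/d_v^2=1+0.0607(1\pm0.103)(N\pm0.229)=0.971\mr{0.067}.
\]
Thus \eqref{eq:boot} holds with room to spare. So $z$ is holomorphic on a
neighbourhood of the closure of $\Omega$, and \eqref{eq:global} holds on all of
$\Omega$.

\emph{Third order estimates.} From \eqref{eq:global} and
$\varphi_{ii}=0.002\pm0.0034$ we get $B=2.4\pm0.4$. Then \eqref{eq:f2} gives
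\[
 \hat\varphi_{12}=(0.002094\pm0.00156)-(0.000061\pm0.00009),
\]
which is the bound on $\hat\varphi_{12}$.

The ratio $y_2/y_1=\kappa_2/\kappa_1=K^R/K^L$ and its inverse are $1\pm0.072$. Since
$|\xi-\eta|\le0.724$, \eqref{eq:taylor} gives $|l-r|\le0.0175$, and so
$|B'|\le0.133$. The five terms of \eqref{eq:f3} are then, in order,
\begin{gather*}
 0\pm0.00027,\qquad 0\pm0.00018,\qquad 0.00012\pm0.00026,\\
 -0.00003\pm0.00014,\qquad -0.00024\pm0.00031 .
\end{gather*}
Their sum has modulus at most $0.00131$. The mirror image is estimated in the same way.

Finally $P_i=0.0554\pm0.0855$, and the six terms of $Q_i$ are
\begin{gather*}
 0.008\pm0.0136,\qquad-0.00157\pm0.00238,\qquad-0.00295\pm0.00348,\\
 0.00048\pm0.00107,\qquad0.00307\pm0.0168,\qquad0.03337\pm0.0171 .
\end{gather*}
Hence $Q_i=0.04\pm0.055$ and $dm_i^2Q_i=0.00996\pm0.017$. By \eqref{eq:f5},
\[
 \hat c'=-0.252\mr{0.088}\,(-0.01592\pm0.049)=0.004\pm0.014 .\qedhere
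\]
\end{proof}

Let $\cU'\subset\cU$ be the set defined by the bounds \eqref{eq:better}. It lies at
positive distance from the complement of $\cU$.

\begin{lemma}\label{lem:henon}
The first renormalizations of the maps $H_{a,1}$ with $4a-14\in D$ form the graph of a
holomorphic map $\Gamma_H\colon D\to\cU'$. The segment joining any point of $\cU'$ to
any point of $\Gamma_H(D)$ lies in $\cU$, at a uniform distance from its complement.
\end{lemma}

\begin{proof}
For the H\'enon recurrence $K=1$, $c=2$ and $z=\sqrt{a-\xi-\eta}$, before the fixed
point is moved to the origin. Hence $\hat T=4a-14$,
$d_v=2+\sqrt{2+\hat T}=4.1314\pm0.031$ and $\gamma=1-2d_v^{-3}$. Moreover
\[
 \hat\varphi=-\tfrac12\log(1+2yN),\qquad y=2\gamma^{-1}d_v^{-3}=0.0292\pm0.0007 .
\]
It follows that $\hat\varphi_1=\hat\varphi_2=-0.03\pm0.0022$, and that the three
second derivatives coincide and are $0.0018\pm0.0003$. In \eqref{eq:f5} we have
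$dm_i^2Q_i=12d^{-5}$, so $\hat c'=0.0055\pm0.001$. This proves the first claim.

Now let $K=(1-t)K^0+tK^1$ with $0\le t\le1$, where $K^0$ comes from $\cU'$ and $K^1$
from $\Gamma_H(D)$. The quantities $k,k',c'$ are affine in $t$. Put
$w_0=(1-t)K^0/K$, $w_1=tK^1/K$ and $e_i=\varphi_i^0-\varphi_i^1$. Then $w_0+w_1=1$ and
\[
 \varphi_{ij}=w_0\varphi^0_{ij}+w_1\varphi^1_{ij}+w_0w_1e_ie_j .
\]
Here $|e_i|\le0.021$ and $|e_1-e_2|\le0.011$. Thus $K^0/K^1=1\mr{0.063}$, which gives
$|w_0|+|w_1|\le1.001$ and $|w_0w_1|\le0.26$. We obtain
$|\varphi_{12}-0.002|\le0.00182$ and $|\varphi_{ii}-\varphi_{12}|\le0.00138$.
\end{proof}

Thus $\cU'$ lies in a single component $\cU_0$ of $\cU$ and has finite Kobayashi
diameter there. By a \emph{graph} we mean a holomorphic map $\Gamma\colon D\to\cU_0$.

\begin{theorem}\label{thm:A}
There is a real, reversible fixed point $E_*=T_*x+\sigma_*$ with
$(T_*,\sigma_*)\in D\times\cU_0$. The derivative of $R|_\cA$ at $E_*$ is compact, and its
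spectrum outside the open unit disc is one simple eigenvalue $\delta>2$. The
unstable manifold contains a graph $\Gamma_*$. Every graph crosses the stable manifold
transversally, at a real point if the graph is real.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:orbit} and \ref{lem:stable}, the holomorphic map
$(\hat T,\sigma)\mapsto(T,\hat\sigma)$ sends $D\times\cU_0$ strictly into itself.
Denote Kobayashi distances by $\varrho$. For two data points, Lemma~\ref{lem:EH} gives
\begin{equation}\label{eq:cone}
 \max\big(\varrho(T,T'),\varrho(\hat\sigma,\hat\sigma')\big)\le
 \theta\max\big(\varrho(\hat T,\hat T'),\varrho(\sigma,\sigma')\big),
\end{equation}
and the same inequality holds for tangent vectors.

Consider two orbit segments $(T_j,\sigma_j)$ and $(T_j',\sigma_j')$, $0\le j\le n$,
with $T_n=T_n'$. Backward induction in \eqref{eq:cone} gives
\begin{equation}\label{eq:contr}
 \varrho(T_j,T_j')\le\theta\varrho(\sigma_j,\sigma_j'),\qquad
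 \varrho(\sigma_{j+1},\sigma_{j+1}')\le\theta\varrho(\sigma_j,\sigma_j').
\end{equation}

Given a graph $\Gamma$, the equation $T=\tau(\hat T,\Gamma(T))$ has a unique solution
$T=G(\hat T)$, by Lemma~\ref{lem:EH}. Renormalizing $G(\hat T)x+\Gamma(G(\hat T))$
gives a new graph, with values in $\cU'$. By \eqref{eq:contr}, the $n$-th transforms
of any two graphs are $O(\theta^n)$ apart. They therefore converge to a unique
invariant graph $\Gamma_*$.

Every $G$ maps $D$ into the concentric disc of radius $0.064<0.13/2$. So it contracts
the hyperbolic metric by a factor less than $1/2$. In particular the map $G_*$
belonging to $\Gamma_*$ has a unique fixed point $T_*$, and
$E_*=T_*x+\Gamma_*(T_*)$ is a fixed point of $R$. The tangent to $\Gamma_*$ is an
eigenvector, with eigenvalue $\delta=1/G_*'(T_*)$, and $|\delta|>2$. The construction
commutes with complex conjugation and with $x_-\leftrightarrow x_+$, both of which
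preserve $\cU_0$. Hence $E_*$ is real and reversible, and $\delta$ is real.

On an arbitrary graph, the compositions of the successive maps $G$ shrink $D$ to one
point. The orbit of that point converges exponentially to $E_*$. Along this orbit
the tangent to the graph grows at least like $2^n$, which gives transversality.

The derivative $DR(E_*)$ is compact, because $RE$ extends to a neighbourhood of the
closure of $\cT$. Let $V$ be its spectral subspace for the eigenvalues of modulus at
least $1$. If $\dim V\ge2$, then for every $n$ some unit vector in $V$ has an $n$-th
image with zero $T$-component. By the infinitesimal form of \eqref{eq:contr}, this image
is $O(\theta^n)$. This is impossible, since the inverse powers of $DR(E_*)|_V$ grow at
most polynomially. Hence $\dim V=1$.

It remains to find the sign of $\delta$. The derivative $\partial\tau/\partial\hat T$
never vanishes, because $\hat T$ is locally a function of $(T,\sigma)$. By
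Lemma~\ref{lem:henon} it has the same sign at all real points of $D\times\cU'$. On a
real graph,
\[
 G'=\frac{\partial\tau/\partial\hat T}{1-(\partial\tau/\partial\sigma)\Gamma'},
\]
and the denominator is positive because $T\mapsto\tau(\hat T,\Gamma(T))$ is a
contraction. It is therefore enough to compute the sign for $\Gamma_H$. There the orbit
of period two is the orbit of period four of $H_{a,1}$ with first coordinates
$\sqrt a,\,u,\,\sqrt a,\,-u$, where $u^2=a-2\sqrt a$. Its trace gives
$\hat T=16a^2-32a^{3/2}-2$, while $T=4a-14$. Both increase with $a$ for $a>4$. Thus
$\delta>2$.
\end{proof}

\section{Dissipative perturbations}

We now leave $\cA$ and finish the proof of Theorem~\ref{thm:hyp}. The point is that
the Jacobian satisfies a closed linear equation.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
By \eqref{eq:inside} and the implicit function theorem, $R$ is analytic near $E_*$ in
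$\cX$. Its derivative is compact for the same reason as before. The bound on $s$ was
obtained in Lemma~\ref{lem:stable}.

Put $J=\log(K^-/K^+)$. By \eqref{eq:K}, $\hat J=J^L+J^R$. Let $j$ be the first
variation of $J$ along a tangent vector at $E_*$. It vanishes exactly when the vector
is tangent to $\cA$. Since $J=0$ at $E_*$, the derivative of $R$ acts on $j$ by
\[
 \mathcal Pj=j^L+j^R ,
\]
where the bonds are those of $E_*$. Constants are multiplied by $2$. Moreover
\[
 (\mathcal Pj)_1=-sj_1^L+\kappa_1(j_2^L+j_1^R),
\]
and the mirror image holds too. By \eqref{eq:global}, $\mathcal P$ therefore contracts the
seminorm $\max_i\sup_\Omega|j_i|$ by the factor $0.264+2\cdot0.071<0.41$.

Let $V$ be the spectral subspace of $DR(E_*)$ in $\cX$ for the eigenvalues of modulus
at least $1$. It is finite dimensional, and by the contraction just proved $j$ is
constant for every vector in $V$. The vectors in $V$ with $j=0$ form the eigenline of
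$\delta$, by Theorem~\ref{thm:A}. So $V$ has at most one further dimension, and on it
the eigenvalue is $2$.

This dimension is present. Indeed, the H\'enon family $H_{a,b}$, renormalized finitely
many times, passes through a point of the local stable manifold with a tangent vector
along which $j$ is a nonzero constant. Under further renormalization $j$ doubles at
each step, while the vector stays in the neighbourhood where $DR$ is close to
$DR(E_*)$. Suppose that $j$ vanished on $V$. Then the operator induced by $DR(E_*)$
on the quotient by the tangent space of $\cA$ would have spectral radius less than $1$.
The same exponential decay in the quotient would hold along an orbit in $\cA$
converging to $E_*$, which contradicts the doubling of $j$.
\end{proof}

The stable manifold of $E_*$ thus has codimension two in $\cX$. The maps on it need
not preserve area, but they do so on average.

\begin{corollary}
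Every real $E\in\cX$ on the stable manifold, sufficiently close to $E_*$, has an
invariant Cantor set on which $F_E$ acts as the dyadic adding machine. Its average
Jacobian on this set is $1$.
\end{corollary}

\begin{proof}
For each $R^nE$ consider the maps $\psi_0(x,X)=(\xi,z)$ and $\psi_1(x,X)=(z,\eta)$ on
the real points of $\Omega$. By \eqref{eq:global} and \eqref{eq:inside}, they contract
the maximum norm by $0.27$ and have disjoint, relatively compact images. Their
successive compositions therefore code a Cantor set by $\{0,1\}^{\mathbb N}$. The
relations $F_E\circ\psi_0=\psi_1$ and $F_E\circ\psi_1=\psi_0\circ F_{RE}$ say that
$F_E$ adds $1$ to the code.

The images of the origin under the compositions of length $n$ form an orbit of period
$2^n$. These orbits equidistribute to the invariant measure of the Cantor set. The
Jacobian of $F_E^{2^n}$ along the $n$-th orbit is the value $K^-(0)$ of $R^nE$, which
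tends to $1$. Hence the mean of the logarithm of the Jacobian is $0$.
\end{proof}

\section{Universality and crossover}

In this section we prove Theorems \ref{thm:univ} and \ref{thm:cross}. We first locate
a period doubling bifurcation on the unstable manifold, and then pull it back to the
family in the usual way, as in \cite{CEK1}.

\begin{lemma}\label{lem:flip}
There is a real point $E^\flat\ne E_*$ on the graph $\Gamma_*$ at which the orbit of
period two has trace $-2$. Near $E^\flat$, the recurrences for which this orbit has a
multiplier $-1$ form an analytic hypersurface $Z\subset\cX$ transversal to $\Gamma_*$.
\end{lemma}

\begin{proof}
In case (B) of Lemma~\ref{lem:orbit}, the map $T\mapsto\tau(\hat T,\Gamma_*(T))$ sends
$D$ strictly into itself. Its fixed point is holomorphic in $\hat T$ near $2$, and it
is real when $\hat T$ is. Since $\hat T$ is in turn a holomorphic function of $T$
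along $\Gamma_*$, we have $d\hat T/dT\ne0$ there. Let $E^\flat$ be the point with
$\hat T=2$. It differs from $E_*$: by the proof of Lemma~\ref{lem:orbit}, the value
$\hat T$ is determined by $T$, $\sigma$ and the orbit $p,v$, and two solutions with the
same $T$ and $\sigma$ have the same orbit, as we check next.

For two orbits in the polydisc \eqref{eq:nh}, subtract the equations $E(p,v,p)=0$, and
likewise the equations $E(v,p,v)=0$. The differences of $p$ and of $v$ then solve a
homogeneous linear system. Its diagonal entries are means of $S=2.028\pm0.0205$. Its
other entries are means of $d_v$ and $d_p$ over the segment joining the two orbits.
Along this segment $T\in D$ is fixed and
\[
 d_v=T+2v\pm0.2,\qquad d_p=T+2p\pm0.2,
\]
by the bounds on $c$ and $K_i$ in that proof. So $|d_v|\le4.8$ and $|d_p|\le0.66$. The
determinant has modulus at least $2^2-4.8\cdot0.66>0$, and the two orbits coincide.

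Finally, $Z$ is given by $\hat T=1+\hat K^-(0)$, and $\hat K^-(0)=1$ on $\Gamma_*$.
Transversality follows from $d\hat T/dT\neq0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:univ} and \ref{thm:cross}]
A family close to $H_{a,1}$ on the stated domain is a family of twist maps. Its
recurrence is close to the H\'enon recurrence for $|x_-|,|x|,|x_+|<3.5$. By
Lemma~\ref{lem:henon}, its first renormalizations form a real graph close to
$\Gamma_H$. The family is therefore transversal, by Theorem~\ref{thm:A}. Exponential
convergence holds at every point of the stable manifold.

Now let $F_{a,b}$ be as in Theorem~\ref{thm:cross}, and consider its renormalizations
at $(a_\infty,1)$. The derivative in $a$ is tangent to $\cA$ and transversal to the
stable manifold there. Along the derivative in $b$, the variation $j$ is a nonzero
constant, which is doubled at every step. Hence the two-parameter family is transversal
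to the stable manifold in $\cX$.

By the inclination lemma, for $i\ge i_0$ the $i$-th renormalization of the family
contains a disc that is $O(\theta^i)$-close to the local unstable manifold $W^u$, for
some $\theta<1$. This holds on a fixed complex neighbourhood, and hence also for
derivatives. In particular the elements of $W^u$ have constant Jacobian $e^\beta$. The
functions $T$ and $\beta$ are coordinates on $W^u$, by the description of $V$ in
Section~4. The curves $U_\beta\subset W^u$ on which $\beta$ is constant satisfy
$R(U_\beta)\supset U_{2\beta}$ locally, and $U_0\subset\Gamma_*$.

The backward orbit of $E^\flat$ in $\Gamma_*$ converges to $E_*$. Let $Z_m$ be the
preimage of $Z$ under $R^m$ near the $m$-th point of this orbit, and fix $m$ large.
Then $Z_m$ and $Z_{m+1}$ cross $U_\beta$ transversally, at distinct points, for all
small $\beta$. Put $M=n-m-1$ and $\beta=2^M\log b$. For large $n$ and small $\beta$,
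define $a_n(b)$ by
\[
 R^MF_{a_n(b),b}\in Z_m .
\]
At this parameter an orbit of period $2^n$ has a multiplier $-1$. For $b=1$ its trace
crosses $-2$ transversally. In the same way $R^MF_{a_{n+1}(b),b}\in Z_{m+1}$.

For $i_0\le i\le M$, let $t_i$ be the difference between the $T$-coordinates of
$R^iF_{a_{n+1}(b),b}$ and $R^iF_{a_n(b),b}$. Increase $\theta<1$ if necessary. Both
points are then within $O(\theta^i+\theta^{M-i})$ of $E_*$. They lie on a curve of
constant Jacobian whose direction is equally close to that of $\Gamma_*$ at $E_*$.
Therefore
\begin{equation}\label{eq:ratio}
 \frac{\delta\,t_i}{t_{i+1}}=1+O(\theta^i+\theta^{M-i}),\qquad
 t_{i_0}=\delta^{\,i_0-M}\,t_M\prod_{i=i_0}^{M-1}\frac{\delta\,t_i}{t_{i+1}} .
\end{equation}

Let $n\to\infty$ with $\beta$ fixed. For fixed $i$, the $i$-th factor converges to a
nonzero number computed from the derivative in $a$ at $(a_\infty,1)$. This number
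depends on the family but not on $\beta$. For fixed $M-i$, the factor converges to the
corresponding ratio for the backward orbits in $W^u$ of the points $U_\beta\cap Z_m$
and $U_\beta\cap Z_{m+1}$. This ratio is nonzero, analytic in $\beta$, and independent
of the family. The same is true of the limit of $t_M$. By the first estimate in
\eqref{eq:ratio} the product converges, uniformly for small complex $\beta$.

Finally, $t_{i_0}/(a_{n+1}(b)-a_n(b))$ tends to a nonzero derivative at
$(a_\infty,1)$. So $\delta^n(a_{n+1}(b)-a_n(b))$ converges to a constant depending on
the family, times a nonvanishing analytic function of $2^n\log b=2^{m+1}\beta$ that
does not depend on it. Normalizing this function at $0$ proves
Theorem~\ref{thm:cross}.

For a one-parameter transversal family the same argument applies within $\cA$, with
$\beta=0$. It gives $a_{n+1}-a_n=A\delta^{-n}(1+o(1))$. Summing over $n$ completes the
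proof of Theorem~\ref{thm:univ}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CLM} A. de Carvalho, M. Lyubich and M. Martens, Renormalization in the
H\'enon family, I: universality but non-rigidity, \emph{J. Stat. Phys.} 121 (2005),
611--669.

\bibitem{CEK1} P. Collet, J.-P. Eckmann and H. Koch, Period doubling bifurcations for
families of maps on $\mathbb R^n$, \emph{J. Stat. Phys.} 25 (1981), 1--14.

\bibitem{CEK2} P. Collet, J.-P. Eckmann and H. Koch, On universality for
area-preserving maps of the plane, \emph{Physica D} 3 (1981), 457--467.

\bibitem{CT} P. Coullet and C. Tresser, It\'erations d'endomorphismes et groupe de
renormalisation, \emph{J. Phys. Colloques} 39 (1978), C5, 25--28.

\bibitem{EH} C. J. Earle and R. S. Hamilton, A fixed point theorem for holomorphic
mappings, \emph{Proc. Sympos. Pure Math.} 16 (1970), 61--65.

\bibitem{EKW} J.-P. Eckmann, H. Koch and P. Wittwer, A computer-assisted proof of
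universality for area-preserving maps, \emph{Mem. Amer. Math. Soc.} 47 (1984).

\bibitem{F} M. J. Feigenbaum, Quantitative universality for a class of nonlinear
transformations, \emph{J. Stat. Phys.} 19 (1978), 25--52.

\bibitem{G} D. Gaidashev, Period doubling renormalization for area-preserving maps and
mild computer assistance in contraction mapping principle, arXiv:1009.0625.

\bibitem{GJ} D. Gaidashev and T. Johnson, Spectral properties of renormalization for
area-preserving maps, arXiv:1412.5900.

\bibitem{GJM} D. Gaidashev, T. Johnson and M. Martens, Rigidity for infinitely
renormalizable area-preserving maps, \emph{Duke Math. J.} 165 (2016), 129--159.

\bibitem{GK} D. Gaidashev and H. Koch, Period doubling in area-preserving maps: an
associated one-dimensional problem, arXiv:0811.2588.

\bibitem{H} R. H. G. Helleman, Self-generated chaotic behavior in nonlinear mechanics,
in \emph{Fundamental Problems in Statistical Mechanics V}, North-Holland, 1980.

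\bibitem{HO} J. H. Hubbard and R. W. Oberste-Vorth, H\'enon mappings in the complex
domain II, in \emph{Real and Complex Dynamical Systems}, Kluwer, 1995.

\bibitem{M} R. S. MacKay, \emph{Renormalisation in Area-Preserving Maps}, World
Scientific, 1993.

\bibitem{Q} G. R. W. Quispel, Analytical crossover results for the Feigenbaum
constants: crossover from conservative to dissipative systems, \emph{Phys. Rev. A} 31
(1985), 3924--3928.

\bibitem{RC} J. A. G. Roberts and H. W. Capel, Area preserving mappings that are not
reversible, \emph{Phys. Lett. A} 162 (1992), 243--248.

\bibitem{R} D. Ruelle, \emph{Elements of Differentiable Dynamics and Bifurcation
Theory}, Academic Press, 1989.

\bibitem{S} D. Str\"angberg, On the invariant Cantor sets of period doubling type of
infinitely renormalizable area-preserving maps, arXiv:1701.06418.

\bibitem{Y} J. Yang, On regular H\'enon-like renormalization, arXiv:2411.08317.

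\bibitem{Z} A. B. Zisook, Universal effects of dissipation in two-dimensional mappings,
\emph{Phys. Rev. A} 24 (1981), 1640--1642.

\end{thebibliography}

\end{document}
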